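\documentclass[reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[left=1.1in,right=1.1in,top=1in,bottom=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks[4]

\title[Hardy-Sobolev-Maz'ya equations]{Classification of all nonnegative solutions for a class of Hardy-Sobolev-Maz'ya equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

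\begin{abstract}
We classify all nonnegative weak solutions of $-\Delta_pu=|y|^{-1}u^{\frac{n(p-1)}{n-p}}$ in $\R^k\times\R^{n-k}$, for $1<p<n$ and $2\le k\le n-1$. No symmetry, finite energy or condition at infinity is assumed. Lin and Ma had treated cylindrically symmetric solutions of finite energy when $k\ge3$. As a consequence, we find the best constant and all extremal functions of the related Hardy-Sobolev-Maz'ya inequality, including the remaining case $k=2$ of a conjecture of Alvino, Ferone and Trombetti.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the following Hardy-Sobolev-Maz'ya inequality with $s=1$, and its Euler-Lagrange equation. We write $x=(y,z)\in\R^k\times\R^{n-k}$, and $D^{1,p}(\R^n)$ is the completion of $C_c^\infty(\R^n)$ in the norm $\|\nabla u\|_{L^p}$.

\begin{theorem}[\cite{BT02}]\label{thm:BT}
Suppose that $n\ge3$, $2\le k\le n$, $1<p<n$ and $0\le s<\min\{p,k\}$. Then
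\begin{equation}\label{hsm}
\left(\int_{\R^n}\frac{|u|^{\frac{p(n-s)}{n-p}}}{|y|^s}\,dx\right)^{\frac{n-p}{p(n-s)}}\le S_{p,s}\left(\int_{\R^n}|\nabla u|^p\,dx\right)^{\frac1p},\qquad u\in D^{1,p}(\R^n),
\end{equation}
and the best constant $S_{p,s}=S(p,s,n,k)$ is attained.
\end{theorem}

When $s=1$, a nonnegative extremal solves, after multiplication by a constant,
\begin{equation}\label{eq}
-\Delta_pu=\frac{u^{q-1}}{|y|}\quad\text{in }\R^n,\qquad q=\frac{p(n-1)}{n-p}.
\end{equation}
By a \emph{solution} we mean a function $u\in W^{1,p}_{\loc}(\R^n)$ with $u\ge0$ and $u\not\equiv0$ which satisfies \eqref{eq} in the sense of distributions. By \eqref{hsm}, every compactly supported $W^{1,p}$ function is then an admissible test function.

The case $s=0$ leads to the critical $p$-Laplace equation. Its positive solutions of finite energy were classified by V\'etois \cite{Vet16} and Sciunzi \cite{Sci16}. The energy assumption was removed for some ranges of $p$ by Catino-Monticelli-Roncoroni \cite{CMR23} and Ou \cite{Ou25}, among others, and recently for all $1<p<n$ by Zhang \cite{Zh26}. See Le \cite{Le26} for the anisotropic equation.

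For $s>0$ and $k<n$, Secchi-Smets-Willem \cite{SSW03} showed that some extremals are cylindrically symmetric. For $p=2$, the finite energy solutions of \eqref{eq} were found by Mancini-Fabbri-Sandeep \cite{MFS06}, and Cao-Li \cite{CL08} removed the energy assumption. These two results rely on the Kelvin transform, which is not available for $p\ne2$. For general $p$, put
\[
u_0(y,z)=C_{p,n,k}\big[(1+|y|)^2+|z|^2\big]^{-\frac{n-p}{2(p-1)}},\qquad
C_{p,n,k}=(k-1)^{\frac{n-p}{p(p-1)}}\Big(\frac{n-p}{p-1}\Big)^{\frac{n-p}p},
\]
and call the functions
\[
U_{\lambda,z_0}(y,z)=\lambda^{\frac{n-p}p}u_0\big(\lambda y,\lambda(z-z_0)\big),\qquad\lambda>0,\ z_0\in\R^{n-k},
\]
\emph{bubbles}. They solve \eqref{eq}. Alvino-Ferone-Trombetti proposed the following.

\begin{conjecture}[\cite{AFT06}]\label{conj}
For $s=1$, the bubbles are extremal functions of \eqref{hsm}.
\end{conjecture}

The closest earlier work is that of Lin-Ma \cite{LM24}. They proved that if $3\le k\le n-1$, then every cylindrically symmetric solution in $D^{1,p}(\R^n)$ is a bubble. This gives the conjecture for such $k$, and Dai-Fu-Zhang \cite{DFZ25} then obtained sharp stability in the same range. Both papers leave $k=2$ open. We remove all three restrictions: the symmetry, the finite energy, and the condition $k\ge3$.

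\begin{theorem}\label{thm:main}
Let $n\ge3$, $2\le k\le n-1$ and $1<p<n$. If $u\in W^{1,p}_{\loc}(\R^n)$ is a nonnegative weak solution of \eqref{eq}, then either $u\equiv0$ or $u=U_{\lambda,z_0}$ for some $\lambda>0$ and $z_0\in\R^{n-k}$.
\end{theorem}

\begin{corollary}\label{cor}
For the same $n,k,p$ and $s=1$, the extremal functions of \eqref{hsm} are exactly the nonzero multiples of bubbles. In particular Conjecture \ref{conj} also holds for $k=2$. With $\gamma=\frac{p(n-1)}{2(p-1)}$,
\[
S_{p,1}=\left[C_{p,n,k}^{\,q}\,\frac{2\pi^{n/2}\,\Gamma(k-1)\,\Gamma(\frac{n-1}{p-1})\,\Gamma(\gamma-\frac{n-k}2)}{\Gamma(\frac k2)\,\Gamma(\gamma)\,\Gamma(2\gamma-n+k)}\right]^{-\frac1{2\gamma}}.
\]
\end{corollary}

The proof has three parts. In Section 2, after the a priori estimates, we bound the failure of radial symmetry in $y$ by the local energy (Proposition \ref{prop:refl}). Testing an equation with a continuous Steiner symmetrization is an idea of Brock \cite{Br00}. We use the unit speed symmetrization of Carrillo-Hittmeir-Volzone-Yao \cite{CHVY19}; its effect on Sobolev seminorms is studied in \cite{DV23}.

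In Section 3 we classify the solutions which are radial in $y$, whatever their energy. The differential identity is a form of the one of Lin-Ma, which descends from \cite{JL88,GV01,SZ02,MFS06}. What is new there is an $L^2$ estimate for second derivatives across $\{y=0\}$ that covers $k=2$, and a cut-off function built from the solution, which makes decay estimates unnecessary.

In Section 4 we show that every solution is radial in $y$, by counting the places where it concentrates. One ingredient, Lemma \ref{lem:neck}, adapts the first contact and Pohozaev argument of Qin-Zhang \cite{QZ26} and Zhang \cite{Zh26}, which has its origin in Schoen's blow-up analysis. An isolation property of bubbles is also used by Li \cite{Li26} for the CR Yamabe equation.

\section{A priori estimates and symmetry properties}

From now on $n,k,p$ are as in Theorem \ref{thm:main}. We set $d=n-k$, $r=|y|$, $\Sigma=\{y=0\}$ and
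\[
p'=\frac p{p-1},\qquad\alpha=\frac{n-p}p,\qquad\kappa=\frac{n-p}{p-1}.
\]
Then
\[
\alpha q=n-1,\quad\alpha(q-p)=p-1,\quad\kappa(q-1)=n,\quad\kappa(q-p)=p,\quad\kappa-\alpha=\frac\alpha{p-1}.
\]
Balls in $\R^n$ are written $B_\rho(x)$, and balls in $\R^d$ are written $B'_\rho(z)$. Unless we say otherwise, $c$ and $C$ are positive constants depending only on $n,k,p$ and on any displayed arguments. Equation \eqref{eq} is invariant under translations in $z$ and under $u\mapsto\ell^\alpha u(\ell\,\cdot)$.

Since $k\ge2$, the set $\Sigma$ has zero $2$-capacity. So an $L^2_{\loc}$ vector field which is divergence free off $\Sigma$ is divergence free across $\Sigma$. Likewise, a function in $W^{1,2}(B_R\setminus\Sigma)$ belongs to $W^{1,2}(B_R)$.

We first state the known results that we use.

\begin{proposition}\label{prop:local}
Let $w\in W^{1,p}(B_2)$ satisfy $|w|\le M$ and $-\Delta_pw=f$ in $B_2$.
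\begin{enumerate}
\item[(a)] \cite{DiB83,Tol84,CM18} If $|f|\le M$, then $\|w\|_{C^{1,\beta}(B_1)}\le C(M)$ for some $\beta\in(0,1)$, and $|\nabla w|^{p-2}\nabla w\in W^{1,2}(B_1)$.
\item[(b)] \cite{KZ99} If $f=\dv F$ with $|F|\le M$, then $\|\nabla w\|_{L^s(B_1)}\le C(M,s)$ for all $s<\infty$.
\item[(c)] \cite{Se64} If $w\ge0$ and $|f|\le M'w^{p-1}$, then $\sup_{B_1}w\le C(M')\inf_{B_1}w$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:global}
The following statements hold.
\begin{enumerate}
\item[(a)] \cite{KM94} If $w\in W^{1,p}_{\loc}(\R^n)$ is continuous and nonnegative and $-\Delta_pw=\mu\ge0$, then $\mu(B_\rho(x))\le C\rho^{n-p}(\inf_{B_\rho(x)}w)^{p-1}$ for every ball.
\item[(b)] \cite{SZ02} The equation $-\Delta_pw=w^{q-1}$, in which $p<q<\frac{np}{n-p}$, has no positive $C^1$ weak solution in $\R^n$.
\item[(c)] \cite{KV86} Let $v$ be $p$-harmonic in $B_1\setminus\{0\}$, with $|x|^\kappa v$ between two positive constants. Then for some $a>0$ the function $w=v-a|x|^{-\kappa}$ is bounded near $0$, and $|x|^{\kappa+1}|\nabla w|\to0$ as $x\to0$.
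\end{enumerate}
\end{proposition}

The next lemma gives the regularity we need near $\Sigma$.

\begin{lemma}\label{lem:reg}
{\rm(a)} If $w\in W^{1,p}(B_2(x_0))$, $|w|\le M$ and $|\Delta_pw|\le M/|y|$, then $\|\nabla w\|_{L^s(B_1(x_0))}\le C(M,s)$ for all $s<\infty$.

{\rm(b)} Every solution is positive, belongs to $W^{1,s}_{\loc}(\R^n)$ for all $s<\infty$, and is $C^1$ off $\Sigma$.
\end{lemma}

\begin{proof}
(a) Extend $f=-\Delta_pw$ by zero and put $F(y,z)=\big(y\int_0^1t^{k-1}f(ty,z)\,dt,\,0\big)$. Then $|F|\le M/(k-1)$, and polar coordinates in $y$ give $\dv F=f$. Proposition \ref{prop:local}(b) applies.

(b) Local boundedness follows from the usual Brezis-Kato and Moser argument, with the measure $d\nu=dx/|y|$. For $\gamma\ge1$ and a cut-off $\zeta$, test \eqref{eq} with $\zeta^pu\min\{u,T\}^{p(\gamma-1)}$. By \eqref{hsm}, the function $g=u\min\{u,T\}^{\gamma-1}$ satisfies
\[
\|\zeta g\|_{L^q(\nu)}^p\le C\gamma^p\Big(\int u^{q-p}(\zeta g)^p\,d\nu+\int|\nabla\zeta|^pg^p\,dx\Big).
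\]
Since $u\in L^q_{\loc}(\nu)$, the part of the first integral over $\{u>N\}$ can be absorbed when $N$ is large. Also $dx\le R\,d\nu$ on $B_R$. Letting $T\to\infty$, we see that $u\in L^{p\gamma}_{\loc}(\nu)$ implies $u\in L^{q\gamma}_{\loc}(\nu)$. So $u\in L^s_{\loc}(\nu)$ for all $s<\infty$. H\"older's inequality now bounds the right side in terms of the $L^{(p+q)/2}(\nu)$ norm of $g$ on $\supp\zeta$, and Moser iteration gives $u\in L^\infty_{\loc}$. The rest follows from (a), Proposition \ref{prop:local}(a) and the strong maximum principle.
\end{proof}

Thus a sequence which satisfies the hypotheses of Lemma \ref{lem:reg}(a) locally uniformly has a subsequence that converges locally uniformly and in $C^1_{\loc}$ off $\Sigma$. By the gradient bounds it also converges in every $W^{1,s}_{\loc}$, $s<\infty$.

A solution is $p$-superharmonic. Comparison with radial $p$-harmonic functions on large annuli gives
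\begin{equation}\label{lower}
u(x)\ge\Big(\min_{\partial B_t(x_0)}u\Big)\min\Big\{1,\frac{t^\kappa}{|x-x_0|^\kappa}\Big\}\qquad\text{for all }x,x_0\in\R^n,\ t>0.
\end{equation}
The next two lemmas use point selection, as in \cite{PQS07}.

\begin{lemma}\label{lem:univ}
Every solution satisfies $u\le C|y|^{-\alpha}$ and $|\nabla u|\le Cu/|y|$.
\end{lemma}

\begin{proof}
By scaling it suffices to consider points with $|y|=1$. Suppose that $u_j(x_j)\to\infty$ for solutions $u_j$ and such points $x_j$. Let $\gamma=p/(q-p)$, and let $\bar x_j$ maximize $(\frac12-|x-x_j|)^\gamma u_j(x)$ on $B_{1/2}(x_j)$. Put $M_j=u_j(\bar x_j)$ and $\delta_j=\frac12-|\bar x_j-x_j|$. Then $\delta_jM_j^{1/\gamma}\to\infty$, and $u_j\le2^\gamma M_j$ on $B_{\delta_j/2}(\bar x_j)$. By Proposition \ref{prop:local}(a), a subsequence of $M_j^{-1}u_j(\bar x_j+M_j^{-1/\gamma}x)$ converges in $C^1_{\loc}(\R^n)$. The limit satisfies $w\ge0$, $w(0)=1$ and $-\Delta_pw=aw^{q-1}$ with $a\in[\frac23,2]$. This contradicts Proposition \ref{prop:global}(b).

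So $u^{q-p}/|y|\le C$ on $B_{1/2}(x_0)$ when $|y_0|=1$. The gradient bound follows by applying Proposition \ref{prop:local}(c) and (a) to $u/u(x_0)$.
\end{proof}

In particular $|\nabla u|^p+u^q/|y|\le C|y|^{-n}$. Since $k<n$, both terms are integrable on every slab $\R^k\times B'_\rho$.

\begin{lemma}\label{lem:harnack}
If $u$ is a solution and $u\le M$ in $B_{2\rho}(x_0)$, then
\[
u(x_0)\ge c\min\Big\{\sup_{B_\rho(x_0)}u,\ M^{-\frac1{p-1}}\rho^{-\kappa}\Big\}.
\]
\end{lemma}

\begin{proof}
Let $\bar x$ maximize $(2\rho-|x-x_0|)^\kappa u(x)$ on $B_{2\rho}(x_0)$. Put $\delta=2\rho-|\bar x-x_0|$, $\bar u=u(\bar x)$ and $t=\min\{\delta/4,\bar u^{-1/\alpha}\}$. On $B_2(\bar x/t)$ the function $w(x)=u(tx)/\bar u$ satisfies $w\le2^\kappa$ and $|\Delta_pw|\le C/|y|$. By Lemma \ref{lem:reg}(a) and Morrey's inequality, $u\ge\bar u/2$ on $B_{ct}(\bar x)$. Then \eqref{lower} gives $u(x_0)\ge c\,\bar u\,t^\kappa\rho^{-\kappa}$. If $t=\delta/4$, we use $\bar u\delta^\kappa\ge\rho^\kappa\sup_{B_\rho(x_0)}u$. Otherwise $\bar ut^\kappa=\bar u^{-1/(p-1)}\ge M^{-1/(p-1)}$.
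\end{proof}

We turn to symmetry. For $\theta\in S^{k-1}$ let $u_\theta(y,z)=u(y-2(y\cdot\theta)\theta,z)$, and define
\[
\mathcal R[u](x)=\int_{S^{k-1}}\big|u^q(x)-u_\theta^q(x)\big|\,\frac{|y\cdot\theta|}{|y|^3}\,d\theta .
\]
A continuous $u\ge0$ is radial in $y$ if and only if $\mathcal R[u]=0$ almost everywhere.

\begin{proposition}\label{prop:refl}
For every solution $u$ and every ball $B'_\rho(z_0)$,
\begin{equation}\label{refl}
\int_{\R^k\times B'_{2\rho}(z_0)}\mathcal R[u]\,dx\le\frac C\rho\int_{\R^k\times B'_{3\rho}(z_0)}|\nabla u|^p\,dx .
\end{equation}
\end{proposition}

\begin{proof}
It suffices to prove, for $\theta\in S^{k-1}$ and $0\le\eta=\eta(z)\in C_c^\infty(\R^d)$, that
\begin{equation}\label{refl1}
\int\eta\,|u^q-u_\theta^q|\,\frac{|y\cdot\theta|}{|y|^3}\,dx\le4q\int|\nabla\eta||\nabla u|^p\,dx .
\end{equation}
We may take $\theta=e_1$. Write $x=(s,y',z)$ with $s=y_1$.

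\emph{Step 1: the symmetrization.} Let $O\subset\R$ be a finite union of bounded open intervals with disjoint closures. Move each interval towards the origin with unit speed, and keep it at rest when its midpoint is $0$. When intervals touch, merge them and continue with the same rule. This defines sets $O^t$, $t\ge0$, with $|O^t|=|O|$.

Under this motion the distance between the midpoints of two intervals does not increase. So, for two such sets $O_1,O_2$ and $\delta>0$, the measure of
\[
\{(s,\tilde s)\in O_1^t\times O_2^t:\ |s-\tilde s|<\delta\}
\]
is nondecreasing in $t$; between merging times this is checked for each pair of intervals. Dividing by $2\delta$ and letting $\delta\to0$, we get the same for $|O_1^t\cap O_2^t|$. In particular, inclusions are preserved.

Let $f\in C^1(\R)$ be positive and tend to $0$ at infinity. By Sard's theorem, $\{f>h\}$ is a set of the above type for almost every $h>0$. Put $f^t=\int_0^\infty\one_{\{f>h\}^t}\,dh$. For almost every $h$, the set $\{f^t>h\}$ agrees with $\{f>h\}^t$ up to a null set. Endpoints move with speed at most one, so $f^t(s)$ lies between the minimum and the maximum of $f$ on $[s-t,s+t]$. For $a,b\ge0$ we have
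\[
(a-b)_+^p=p(p-1)\iint_{0<h'<h}(h-h')^{p-2}\,\one_{\{a>h\}}\big(1-\one_{\{b>h'\}}\big)\,dh'dh .
\]
Hence any two such functions $f,g$ satisfy
\begin{equation}\label{contr}
\iint_{|s-\tilde s|<\delta}|f^t(s)-g^t(\tilde s)|^p\,ds\,d\tilde s\le\iint_{|s-\tilde s|<\delta}|f(s)-g(\tilde s)|^p\,ds\,d\tilde s .
\end{equation}

By Lemmas \ref{lem:reg} and \ref{lem:univ}, we can apply this construction to $u(\cdot,y',z)$ whenever $y'\ne0$. The resulting function $u^t$ satisfies
\begin{equation}\label{close}
|u^t(x)-u(x)|\le\max_{|a|\le t}|u(x+ae_1)-u(x)|\le\int_{-t}^t|\nabla u(x+ae_1)|\,da .
\end{equation}
Applying \eqref{contr} to each pair of lines gives
\[
\iint_{|x-\tilde x|<\delta}\eta(z)|u^t(x)-u^t(\tilde x)|^p\,dx\,d\tilde x\le\iint_{|x-\tilde x|<\delta}\eta(z)|u(x)-u(\tilde x)|^p\,dx\,d\tilde x .
\]
Divide by $\delta^{n+p}$ and let $\delta\to0$. The characterization of $W^{1,p}$ by averaged difference quotients \cite{BBM01} shows that $u^t\in W^{1,p}_{\loc}(\R^n)$ and
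\begin{equation}\label{PS}
\int\eta|\nabla u^t|^p\le\int\eta|\nabla u|^p .
\end{equation}

\emph{Step 2: an upper bound.} We test \eqref{eq} with $\eta(u^t-u)$. This is allowed, because by Lemma \ref{lem:univ} a cut-off at $|y|\sim R$ produces an error $O(R^{k-n})$. By \eqref{PS} and H\"older's inequality, $\int\eta|\nabla u|^{p-2}\nabla u\cdot\nabla(u^t-u)\le0$. The measure $|\nabla\eta|\,dx$ is invariant under translations in $y$, so \eqref{close} gives
\[
\int\eta\,\frac{u^{q-1}}{|y|}(u^t-u)\le\int|\nabla\eta||\nabla u|^{p-1}|u^t-u|\le2t\int|\nabla\eta||\nabla u|^p .
\]
On $\R^k\times\supp\eta$ we have $|u^t/u-1|=O(t^{3/4})$ uniformly as $t\to0$. Indeed, $u$ is positive and locally $C^{3/4}$, and $|\nabla\log u|\le C/|y|$. Hence $(u^t)^q-u^q=qu^{q-1}(u^t-u)+O(t^{3/2})u^q$ there, and
\begin{equation}\label{upper}
\limsup_{t\downarrow0}\frac1t\int\eta\,\frac{(u^t)^q-u^q}{|y|}\le2q\int|\nabla\eta||\nabla u|^p .
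\end{equation}

\emph{Step 3: a lower bound.} Fix $y'\ne0$ and let $\omega(s)=(s^2+|y'|^2)^{-1/2}$. For $O=\bigcup_i(a_i,b_i)$ as in Step 1, the function $t\mapsto\int_{O^t}\omega$ is nondecreasing. Its right derivative at $0$ is
\begin{align*}
\sum_i|\omega(a_i)-\omega(b_i)|&=\frac12\sum_i\int_\R\big|\one_{(a_i,b_i)}(s)-\one_{(a_i,b_i)}(-s)\big|\,|\omega'(s)|\,ds\\
&\ge\frac12\int_\R\big|\one_O(s)-\one_O(-s)\big|\,\frac{|s|}{|y|^3}\,ds .
\end{align*}
Take $O=\{u(\cdot,y',z)>h\}$ and integrate against $qh^{q-1}\eta(z)\,dh\,dy'dz$. By Fatou's lemma, the left side of \eqref{upper} is at least half the left side of \eqref{refl1}.
\end{proof}

\section{Classification of solutions which are radial in $y$}

The aim of this section is the following special case of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:sym}
Every solution of the form $u=u(|y|,z)$ is a bubble.
\end{theorem}

Let $u$ be such a solution. Write $u=c_0\phi^{-\alpha}$, where $c_0^{q-p}=(k-1)\alpha^{p-1}$, and set
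\[
X=|\nabla\phi|^{p-2}\nabla\phi,\qquad P=\frac{|X|^{p'}}{p'\phi},\qquad e=\nabla r=\Big(\frac y{|y|},0\Big),\qquad V=X-e .
\]
Off $\Sigma$, equation \eqref{eq} becomes $\dv X=nP+\frac{k-1}r$, that is,
\begin{equation}\label{divV}
\dv V=nP .
\end{equation}
We write $DV=(V^i_j)$ with $V^i_j=\partial_jV^i$, and we sum over repeated indices. By \eqref{divV}, the matrix
\[
E=DV-PI
\]
is trace free.

By Lemma \ref{lem:reg}, $V$ and $P$ lie in $L^s_{\loc}(\R^n)$ for all $s<\infty$. By Proposition \ref{prop:local}(a), $X$, $V$ and $P$ are continuous and $W^{1,2}_{\loc}$ off $\Sigma$. The set $Z=\{x\notin\Sigma:\nabla\phi(x)=0\}$ is null, since $DX=0$ almost everywhere on it while $\dv X>0$. Outside $Z\cup\Sigma$ the function $\phi$ is smooth.

Let $H=D^2r$. The symmetry of $\phi$ gives
\begin{equation}\label{H}
H\nabla\phi=0,\qquad HV=0 .
\end{equation}
The matrix $\mathcal N=I+(p-2)\nabla\phi\otimes\nabla\phi/|\nabla\phi|^2$ has eigenvalues $1$ and $p-1$, and $\mathcal NH=H$. So $DV=\mathcal N(|\nabla\phi|^{p-2}D^2\phi-H)$, and both $DV$ and $E$ have the form $\mathcal NS$ with $S$ symmetric. Since $\tr((\mathcal NS)^2)=|\mathcal N^{1/2}S\mathcal N^{1/2}|^2$, we have almost everywhere
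\begin{equation}\label{coer}
\tr((DV)^2)\ge c|DV|^2,\qquad\tr(E^2)\ge c|E|^2 .
\end{equation}

The following estimate lets us include $k=2$.

\begin{lemma}\label{lem:W12}
$V\in W^{1,2}_{\loc}(\R^n)$.
\end{lemma}

\begin{proof}
For $\psi\in C_c^\infty(\R^n\setminus\Sigma)$ we have
\begin{equation}\label{null}
\int\psi\tr((DV)^2)=\int\Big[\psi(\dv V)^2+2(V\cdot\nabla\psi)\dv V+\psi_{ij}V^iV^j\Big].
\end{equation}
For smooth fields this is integration by parts, and it extends to $V$ by approximation.

Let $0\le\zeta\in C_c^\infty(\R^n)$ and $0<\gamma<1$. Take $\psi=\zeta r^\gamma\chi(r/\varepsilon)$, where $\chi$ is smooth and nondecreasing, $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. The integrand on the right is bounded by $C(\zeta)r^{\gamma-2}(|V|^2+P^2)$ on $\supp\zeta$. This is integrable, because $r^{\gamma-2}\in L^s_{\loc}$ for some $s>1$. Letting $\varepsilon\to0$, with monotone convergence on the left, we obtain \eqref{null} for $\psi=\zeta r^\gamma$. By \eqref{H},
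\[
(r^\gamma)_{ij}V^iV^j=\gamma(\gamma-1)r^{\gamma-2}(V\cdot e)^2\le0 .
\]
Dropping this term and using \eqref{coer}, we get
\[
\int\zeta r^\gamma|DV|^2\le C(\zeta)\int_{\supp\zeta}\frac{|V|^2+P^2}r<\infty ,
\]
with a constant independent of $\gamma$. Now let $\gamma\to0$.
\end{proof}

We can now state the identity on all of $\R^n$. The vector field of Lin-Ma \cite{LM24} corresponds to $\phi^{1-n}EV$.

\begin{proposition}\label{prop:id}
Almost everywhere,
\begin{equation}\label{gradP}
\phi P_j=\phi_iE^i_j .
\end{equation}
For every compactly supported $\Psi\in W^{1,2}(\R^n;\R^n)$,
\begin{equation}\label{id}
\int\phi^{1-n}E^i_j\,\partial_i\Psi^j\,dx=0 .
\end{equation}
\end{proposition}

\begin{proof}
Differentiate $\phi P=|X|^{p'}/p'$ and use $\nabla\phi=|X|^{p'-2}X$. This gives
\[
\phi P_j=\phi_iX^i_j-P\phi_j=\phi_i(E^i_j+H_{ij}),
\]
and \eqref{gradP} follows from \eqref{H}. By \eqref{divV}, $\partial_iE^i_j=(n-1)P_j$ in distributions off $\Sigma$. Since $\phi$ is $C^1$ there,
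\[
\partial_i(\phi^{1-n}E^i_j)=(n-1)\phi^{-n}(\phi P_j-\phi_iE^i_j)=0\qquad\text{in }\R^n\setminus\Sigma .
\]
By Lemma \ref{lem:W12}, $\phi^{1-n}E\in L^2_{\loc}(\R^n)$. So the equation holds across $\Sigma$, and \eqref{id} follows by density.
\end{proof}

For a bubble, $x-V/P$ is constant and equal to the center $(0,z_0)$. This suggests evaluating the cut-off function at $x-V/P$ instead of $x$, so that its gradient is controlled by $E$. Since $P$ may vanish, we use in place of $V/P$ the field
\[
b=p'\phi\,g^{-p'}V,\qquad g=\max\{|X|,1\}.
\]
It is continuous and $W^{1,2}_{\loc}$ off $\Sigma$.

\begin{lemma}\label{lem:b}
Almost everywhere, $|V|\,|Db-I|\le C|b|\,|E|$.
\end{lemma}

\begin{proof}
It suffices to show that $|Db-I|\le C\phi g^{-p'}|E|$. On $\{|X|\ge1\}$ we have $b=V/P$, so almost everywhere on this set
\[
Db-I=\frac EP-\frac{V\otimes\nabla P}{P^2}.
\]
By \eqref{gradP}, $|V||\nabla P|\le2|X||\nabla\phi||E|/\phi=2p'P|E|$. Hence $|Db-I|\le C|E|/P$, as required.

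On $\{|X|<1\}$ we have $b=p'\phi V$, so $Db=p'\phi E+|X|^{p'}I+p'V\otimes\nabla\phi$. Thus $|Db-I|\le C(\phi|E|+1)$, and it remains to show that $\phi|E|\ge c$. Since $k\ge2$, there is a unit vector $\xi\in\R^k\times\{0\}$ orthogonal to $e$. By symmetry,
\[
E\xi=\Big(\frac{X\cdot e-1}r-P\Big)\xi .
\]
Lemma \ref{lem:univ} says that $\phi\ge cr$. Therefore
\[
\phi|E|\ge\frac\phi r(1-|X|)+\frac{|X|^{p'}}{p'}\ge c .\qedhere
\]
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:sym}.}
Let $R\ge1$, $0<\varepsilon\le\frac12$ and $\delta(x)=(R-|x|)_+$. Put $G=\{|b|>\varepsilon\delta\}$ and
\[
\hat b=\begin{cases}b&\text{outside }G,\\ \varepsilon\delta\,b/|b|&\text{in }G,\end{cases}
\qquad\qquad\zeta(x)=\delta\big(x-\hat b(x)\big).
\]
The field $\hat b$ is a Lipschitz function of $(b,\delta)$. So $\hat b$ and $\zeta$ are $W^{1,2}_{\loc}$ off $\Sigma$, and $|\nabla\zeta|\le|I-D\hat b|$. Since $|\hat b|\le\delta/2$, we have $\delta/2\le\zeta\le2\delta$. In $G$,
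\[
|D\hat b|\le\varepsilon+\frac{\varepsilon\delta}{|b|}|Db|\le C+\frac{\varepsilon\delta}{|b|}|Db-I| .
\]
Using Lemma \ref{lem:b} both in $G$ and outside $G$, we obtain
\begin{equation}\label{cut}
|V||\nabla\zeta|\le C\varepsilon\delta|E|+C|V|\one_G .
\end{equation}

Let $m=2n$. By \eqref{cut} and Lemma \ref{lem:W12}, $\Psi=\zeta^mV$ is admissible in \eqref{id}. Since $E^i_jV^j_i=\tr(E^2)$, \eqref{coer} and \eqref{cut} give
\[
\int\phi^{1-n}\delta^m|E|^2\le C\varepsilon\int\phi^{1-n}\delta^m|E|^2+C\int_G\phi^{1-n}\delta^{m-1}|E||V| .
\]
All these integrals are finite. Fix $\varepsilon=\varepsilon(n,k,p)$ small and apply Young's inequality to get
\begin{equation}\label{cacc}
\int_{B_R}\phi^{1-n}\delta^m|E|^2\le C\int_{G\cap B_R}\delta^{m-2}\phi^{1-n}|V|^2 .
\end{equation}

We have $|V|\le2g$. So in $G\cap B_R$ we have $\varepsilon\delta<|b|\le2p'\phi g^{-1/(p-1)}$, which means that $1\le g\le(C\phi/\delta)^{p-1}$. Therefore
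\[
\phi\ge c\delta\quad\text{and}\quad\delta^{m-2}\phi^{1-n}|V|^2\le C\delta^{m-2p}\phi^{2p-1-n}\qquad\text{in }G\cap B_R .
\]
If $2p\le n+1$, the last quantity is at most $C\delta^{m-1-n}$, and the right side of \eqref{cacc} is at most $CR^{m-1}$. If $2p>n+1$, we use the bound $\phi\le C(u)R^{p'}$ in $B_R$, which follows from \eqref{lower}. The right side of \eqref{cacc} is then at most
\[
C(u)R^{n+m-2p+p'(2p-1-n)}=C(u)R^{m-\kappa}.
\]
In both cases
\[
\int_{B_{R/2}}\phi^{1-n}|E|^2\le C(u)(R^{-1}+R^{-\kappa}).
\]
Letting $R\to\infty$ gives $E=0$.

By \eqref{gradP}, $P$ equals a constant $\lambda$ on the connected set $\R^n\setminus\Sigma$, and $\lambda>0$ because $Z$ is null. Then $DV=\lambda I$, so $V=\lambda(x-x_0)$. The $y$-component of $V$ is everywhere parallel to $y$, so $x_0=(0,z_0)$. Finally,
\[
\phi=\frac{|V+e|^{p'}}{p'\lambda}=\frac1{p'\lambda}\big[(1+\lambda|y|)^2+\lambda^2|z-z_0|^2\big]^{p'/2}.
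\]
Since $c_0(p')^\alpha=C_{p,n,k}$, this says that $u=U_{\lambda,z_0}$.\qed

\section{Classification of all solutions}

By Proposition \ref{prop:refl} and Theorem \ref{thm:sym}, it remains to prove that the energy of any solution in $\R^k\times B'_\rho$ is $o(\rho)$ as $\rho\to\infty$. We first show that a solution close to a bubble keeps the decay of that bubble for as long as it stays bounded. The argument follows the scheme of \cite{QZ26,Zh26}.

\begin{lemma}\label{lem:neck}
Let solutions $u_j$ converge locally uniformly to a bubble $U$. Suppose that $u_j\le M$ in $B_{2\rho_j}$, where $M$ is independent of $j$. Then $u_j\le2U$ in $\overline{B_{\rho_j}}$ for all large $j$.
\end{lemma}

\begin{proof}
Suppose that this fails along a subsequence. Let $x_j$ be a point of $\{u_j\ge2U\}$ nearest to the origin, and let $s_j=|x_j|\le\rho_j$. Then $s_j\to\infty$, $u_j\le2U$ in $B_{s_j}$, and $u_j(x_j)=2U(x_j)$. We may assume that $\xi_j=x_j/s_j\to\xi$. Put
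\[
v_j(x)=s_j^\kappa u_j(s_jx),\qquad\Phi(x)=a|x|^{-\kappa},\qquad a=\lim_{|x|\to\infty}|x|^\kappa U(x).
\]
Then $-\Delta_pv_j=s_j^{-1}v_j^{q-1}/|y|$ and $v_j(\xi_j)\to2a$.

\emph{Step 1: the limit of $v_j$.} For $0<\tau\le\frac14$, Lemma \ref{lem:harnack} in $B_{2\tau s_j}(x_j)$ gives
\[
v_j(\xi_j)\ge c\min\Big\{\sup_{B_\tau(\xi_j)}v_j,\ M^{-\frac1{p-1}}\tau^{-\kappa}\Big\}.
\]
Fix $\tau$ with $cM^{-1/(p-1)}\tau^{-\kappa}>3a$. Then the $v_j$ are uniformly bounded on $B_\tau(\xi_j)$. So they are locally uniformly bounded on the connected open set $\Omega=(B_1\setminus\{0\})\cup B_{\tau/2}(\xi)$. By Lemma \ref{lem:reg}, a subsequence converges locally uniformly and in $W^{1,p}_{\loc}(\Omega)$ to a $p$-harmonic function $v$. We have $v\le2\Phi$ in $B_1\setminus\{0\}$ and $v(\xi)=2\Phi(\xi)$. Apply \eqref{lower} to $u_j$ on $B_t(0)$, and let $j\to\infty$ and then $t\to\infty$. This gives $v\ge\Phi$.

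The function $w=v-\Phi$ solves
\begin{equation}\label{lin}
\dv(\mathcal A\nabla w)=0,\qquad\mathcal A=\int_0^1\mathcal B(\nabla\Phi+t\nabla w)\,dt,
\end{equation}
where $\mathcal B$ is the Hessian of $|\cdot|^p/p$. The eigenvalues of $\mathcal A$ are comparable to $(|\nabla\Phi|+|\nabla v|)^{p-2}$, so \eqref{lin} is locally uniformly elliptic. Since $w\ge0$ and $w(\xi)>0$, we have $w>0$ in $\Omega$.

\emph{Step 2: behavior at the origin.} Let $\zeta\in C_c^\infty(B_1)$ equal $1$ near $0$. By dominated convergence,
\[
\int|\nabla v|^{p-2}\nabla v\cdot\nabla\zeta=\lim_{j\to\infty}\int\zeta\Big(\frac x{s_j}\Big)\frac{u_j^{q-1}}{|y|}=\int_{\R^n}\frac{U^{q-1}}{|y|}=:\mu_0\in(0,\infty).
\]
The same computation with $U$ in place of $u_j$ gives $\int|\nabla\Phi|^{p-2}\nabla\Phi\cdot\nabla\zeta=\mu_0$. So the constant that Proposition \ref{prop:global}(c) attaches to $v$ is our $a$, and $w$ is bounded near $0$.

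For $0<\varepsilon<1$, the $p$-harmonic function $(1-\varepsilon)\Phi+\min_{\partial B_{1/2}}w$ lies below $v$ on $\partial B_{1/2}$ and near $0$. Hence it lies below $v$ in $B_{1/2}\setminus\{0\}$. Letting $\varepsilon\to0$, we find that
\[
w_0:=\liminf_{x\to0}w(x)\in(0,\infty).
\]

Choose points $x_i'\to0$ with $w(x_i')\to w_0$. Put $t_i=|x_i'|$, $w_i=w(t_i\,\cdot)$ and
\[
\tilde v_i=t_i^\kappa v(t_i\,\cdot)=\Phi+t_i^\kappa w_i .
\]
Locally in $\R^n\setminus\{0\}$, the $\tilde v_i$ are bounded in $C^{1,\beta}$ and converge to $\Phi$ in $C^1$. So the $w_i$ solve equations of the form \eqref{lin}, with local ellipticity and $C^\beta$ bounds independent of $i$. By Schauder estimates, a subsequence converges in $C^1_{\loc}(\R^n\setminus\{0\})$ to a solution of $\dv(\mathcal B(\nabla\Phi)\nabla w_\infty)=0$. We have $w_\infty\ge w_0$, with equality at a point of the unit sphere. Hence $w_\infty\equiv w_0$.

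\emph{Step 3: the Pohozaev identity.} Define
\[
J(v)=(x\cdot\nabla v+\alpha v)|\nabla v|^{p-2}\nabla v-\frac1p|\nabla v|^px .
\]
For $f\in C^1$ and $Y\in W^{1,2}_{\loc}$, approximation gives $\partial_i(Y^if_l)-\partial_l(Y^if_i)=f_l\dv Y-f_iY^i_l$. When $Y=|\nabla f|^{p-2}\nabla f$, this reads $\partial_i(Y^if_l)=f_l\Delta_pf+\frac1p\partial_l|\nabla f|^p$. It follows that $\dv J(f)=(x\cdot\nabla f+\alpha f)\Delta_pf$. Taking $f=v_j$ and using $\alpha q=n-1$, we get
\[
\dv\Big(J(v_j)+\frac{v_j^q}{qs_j|y|}\,x\Big)=0
\]
off $\Sigma$. This also holds across $\Sigma$. To see it, insert the cut-off $\chi(r/\varepsilon)$ from Lemma \ref{lem:W12}. The error is at most $C\varepsilon^{-1}\int_{\{r<2\varepsilon\}}(|J(v_j)|+v_j^q)$ over a bounded set, because $x\cdot e=r$. It tends to $0$, since $k\ge2$ and $J(v_j)\in L^s_{\loc}$ for all $s<\infty$.

Letting $j\to\infty$, we get $\int J(v)\cdot\nabla\zeta=0$ for every $\zeta$ as in Step 2. By scaling, the same holds for $\tilde v_i$. Also $J(\Phi)=0$, since $\kappa=\alpha p'$. As $w_i\to w_0$ in $C^1$ on $\supp\nabla\zeta$,
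\[
0=t_i^{-\kappa}\int\big(J(\Phi+t_i^\kappa w_i)-J(\Phi)\big)\cdot\nabla\zeta\longrightarrow\alpha w_0\int|\nabla\Phi|^{p-2}\nabla\Phi\cdot\nabla\zeta=\alpha w_0\mu_0>0 .
\]
This is a contradiction.
\end{proof}

For a solution $u$, let $\mu_u$ be the measure $u^{q-1}|y|^{-1}dx$. Put $Q_0=[-\frac12,\frac12]^d$ and $W_L=\{L^{-1}<|y|<L,\ |z|<L\}$. In the next lemma it is essential that $K$ does not depend on $M$.

\begin{lemma}\label{lem:good}
For every $A\ge1$ there is $K=K(A)\ge1$, and for every $M\ge1$ there is then $L=L(A,M)\ge2$, with the following property. Suppose that a solution $u$ exceeds $1$ somewhere in $\R^k\times Q_0$ and satisfies
\begin{gather}
u(y,z)\le\big[A(1+|z|)^{d+1}\big]^\alpha\quad\text{whenever }|z|\le L,\label{g1}\\
\int_{W_L}\mathcal R[u]\,dx\le L^{-1}.\label{g2}
\end{gather}
Then $\mu_u(B_{1/2})\ge K^{-1}$, and $\inf_{B_s}u\le Ks^{-\kappa}$ for every $s>0$ such that $u\le M$ in $B_s$.
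\end{lemma}

\begin{proof}
Consider the bubbles $U=U_{\lambda,z_0}$ that reach the value $1$ in $\R^k\times Q_0$ and satisfy \eqref{g1} for all $z$. The first condition gives $\lambda\ge c$ and $\dist(z_0,Q_0)\le C\lambda^{-1/p}\le C$. The second then gives $\lambda\le CA$. So we can choose $K=K(A)$ such that all these bubbles satisfy
\[
\mu_U(B_{1/2})\ge2K^{-1},\qquad U(x)\le2^{-\kappa-1}K|x|^{-\kappa}.
\]

Suppose that for some $M$ no $L$ works, and take counterexamples $u_j$ with $L_j\to\infty$. By \eqref{g1} and Lemma \ref{lem:reg}, a subsequence converges locally uniformly to a nonnegative weak solution $U$ of \eqref{eq}. By Lemma \ref{lem:univ}, the points where $u_j>1$ have $|y|\le C$. So $U$ reaches the value $1$ in $\R^k\times Q_0$. By \eqref{g2}, $\mathcal R[U]=0$. Theorem \ref{thm:sym} shows that $U$ is one of the bubbles above.

Hence $\mu_{u_j}(B_{1/2})\ge K^{-1}$ for large $j$. So there must be radii $s_j$ with $u_j\le M$ in $B_{s_j}$ and $\inf_{B_{s_j}}u_j>Ks_j^{-\kappa}$. But Lemma \ref{lem:neck} gives $u_j\le2U\le Ks_j^{-\kappa}$ on $\partial B_{s_j/2}$ for large $j$, a contradiction.
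\end{proof}

Now fix a solution $u$. For a half-open dyadic cube $Q\subset\R^d$, let $\ell_Q\in2^{\mathbb Z}$ be its side and $z_Q$ its center, and put $x_Q=(0,z_Q)$. We call $\ell_Q^{-1}$ the \emph{weight} of $Q$. We say that $Q$ is \emph{marked} if $u>\ell_Q^{-\alpha}$ somewhere in $\R^k\times Q$. Define a measure on $\R^d$ by
\[
\sigma(F)=\sum_{Q\text{ marked},\ z_Q\in F}\ell_Q^{-1}.
\]
The dyadic cubes with center in a ball of radius $\rho$ and side larger than $\tau\rho$ have total weight at most $C(\tau)/\rho$. Since $u$ is bounded on each slab, the marked cubes with center in a given ball have sides bounded from below. So $\sigma$ is locally finite. It controls the energy as follows.

\begin{lemma}\label{lem:energy}
For $0<\tau\le d^{-1/2}$ and every ball $B'_\rho(z_0)$,
\[
\frac1\rho\int_{\R^k\times B'_{3\rho}(z_0)}|\nabla u|^p\le C\tau\,\sigma\big(B'_{5\rho}(z_0)\big)+\frac{C(\tau)}\rho .
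\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:univ}, the region $|y|\ge\rho$ contributes at most $C$ to the integral. Let $T=\{|y|<2\rho\}\times B'_{4\rho}(z_0)$. Caccioppoli's inequality and the bound $\rho^{-p}u^p\le\rho^{-n}+\rho^{-1}u^q$ show that the region $|y|<\rho$ contributes at most $C+C\int_Tu^q/|y|$.

Let $\ell_0$ be the dyadic number in $(\tau\rho/2,\tau\rho]$. The set $\{u\le\ell_0^{-\alpha}\}$ contributes at most $C(\tau)$ to $\int_Tu^q/|y|$. At any other point $(y,z)\in T$ we have $\ell^{-\alpha}<u\le(\ell/2)^{-\alpha}$ for some dyadic $\ell\le\ell_0$. Then $|y|\le C\ell$ by Lemma \ref{lem:univ}, and $z$ lies in a marked cube of side $\ell$ with center in $B'_{5\rho}(z_0)$. The points assigned in this way to one cube contribute at most $C\ell^{1-n}\ell^{k-1}\ell^d=C$. Each of these cubes has weight at least $1/(\tau\rho)$, so there are at most $\tau\rho\,\sigma(B'_{5\rho}(z_0))$ of them.
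\end{proof}

The next proposition is the main estimate. Proposition \ref{prop:refl} controls the cubes near which $u$ is far from symmetric. Every other marked cube either is large, or can be charged to a much smaller marked cube, which has much larger weight.

\begin{proposition}\label{prop:count}
For every $\varepsilon>0$ and every ball $B'_\rho(z_0)$,
\begin{equation}\label{count}
\sigma\big(B'_\rho(z_0)\big)\le\varepsilon\,\sigma\big(B'_{5\rho}(z_0)\big)+C(\varepsilon)\,\rho^{-p}\Big(\inf_{B_{2\rho}((0,z_0))}u\Big)^{p-q}.
\end{equation}
\end{proposition}

\begin{proof}
Write $\sigma_5=\sigma(B'_{5\rho}(z_0))$ and $\Theta=\rho^{-p}(\inf_{B_{2\rho}((0,z_0))}u)^{p-q}$. By Lemma \ref{lem:univ}, $\rho^{-1}\le C\Theta$.

We use three parameters, to be fixed in this order at the end: a number $A\ge1$, an integer $N$ with $2^N\ge2^{d+1}A$, and a number $\tau>0$. Put $M=2^{(N+1)\alpha}$, and take $K=K(A)$ and $L=L(A,M)$ from Lemma \ref{lem:good}. We require $\tau(L+\sqrt d)\le1$.

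The cubes of side larger than $\tau\rho$ contribute at most $C(\tau)\Theta$ to the left side of \eqref{count}. Let $\mathcal F$ be the family of marked cubes with $z_Q\in B'_\rho(z_0)$ and $\ell_Q\le\tau\rho$. For $Q\in\mathcal F$, the solution
\[
u_Q(x)=\ell_Q^\alpha u(x_Q+\ell_Qx)
\]
exceeds $1$ somewhere in $\R^k\times Q_0$. We call $Q\in\mathcal F$ \emph{good} if $u_Q$ satisfies \eqref{g1} and \eqref{g2}.

\emph{Step 1: cubes for which \eqref{g1} fails.} For such a cube $Q$, of side $\ell$, there is a point $(y,z)$ with $|z-z_Q|\le L\ell$ and
\[
u(y,z)>t^{-\alpha},\qquad t=\frac\ell A\Big(1+\frac{|z-z_Q|}\ell\Big)^{-d-1}.
\]
Assign to $Q$ the dyadic cube $Q'\ni z$ of side $\ell'\in[t,2t)$. It is marked, and its center lies in $B'_{5\rho}(z_0)$. Since $\ell'<2t\le2\ell/A$, we have
\[
\ell>\frac{A\ell'}2,\qquad1+\frac{|z_{Q'}-z_Q|}\ell\le C\Big(\frac\ell{A\ell'}\Big)^{\frac1{d+1}}.
\]
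So a given $Q'$ is assigned to at most $C(\ell/(A\ell'))^{d/(d+1)}$ cubes of side $\ell$. The total weight of the cubes to which $Q'$ is assigned is therefore at most
\[
C\sum_{\ell\in2^{\mathbb Z},\ \ell>A\ell'/2}\frac1\ell\Big(\frac\ell{A\ell'}\Big)^{\frac d{d+1}}\le\frac C{A\ell'}.
\]
Summing over $Q'$, the cubes of this step have total weight at most $CA^{-1}\sigma_5$.

\emph{Step 2: cubes for which \eqref{g2} fails.} By scaling, such a cube satisfies
\[
\frac1{\ell_Q}\le\frac L{\ell_Q}\int_{W_L}\mathcal R[u_Q]=L\int_{x_Q+\ell_QW_L}\mathcal R[u].
\]
The sets $x_Q+\ell_QW_L$ lie in $\R^k\times B'_{2\rho}(z_0)$. A point $(y,z)$ belongs to one of them only if $|y|/L<\ell_Q<L|y|$ and $|z-z_Q|<L\ell_Q$, so they overlap at most $C(L)$ times. By Proposition \ref{prop:refl} and Lemma \ref{lem:energy}, the cubes of this step have total weight at most $C(L)\tau\sigma_5+C(L,\tau)\Theta$.

\emph{Step 3: good cubes of equal size are sparse.} For a good cube $Q$, let $\rho_Q$ be the largest radius in $(0,\rho]$ such that $u\le M\ell_Q^{-\alpha}$ in $B_{\rho_Q}(x_Q)$. By \eqref{g1} and the choice of $N$, we have $\rho_Q\ge\ell_Q$. After scaling, Lemma \ref{lem:good} gives
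\begin{equation}\label{goodQ}
\mu_u\big(B_{\ell_Q/2}(x_Q)\big)\ge K^{-1}\ell_Q^\alpha,\qquad\inf_{B_{\rho_Q}(x_Q)}u\le K\ell_Q^{\frac\alpha{p-1}}\rho_Q^{-\kappa}.
\end{equation}
The second inequality and Proposition \ref{prop:global}(a) give $\mu_u(B_{4\rho_Q}(x_Q))\le CK^{p-1}\ell_Q^\alpha$. The balls in the first inequality are disjoint for distinct cubes of equal side. Hence
\begin{equation}\label{sparse}
\#\big\{\tilde Q\text{ good}:\ \ell_{\tilde Q}=\ell_Q,\ |z_{\tilde Q}-z_Q|\le3\rho_Q\big\}\le CK^p .
\end{equation}

\emph{Step 4: good cubes with $\rho_Q=\rho$.} By \eqref{sparse}, there are at most $CK^p$ of these with any given side. Since $B_\rho(x_Q)\subset B_{2\rho}((0,z_0))$, the second inequality in \eqref{goodQ}, raised to the power $q-p$, gives $\ell_Q^{-1}\le K^{q-p}\Theta$. Summing a geometric series, their total weight is at most $C(K)\Theta$.

\emph{Step 5: good cubes with $\rho_Q<\rho$.} For such a cube there is a point $(y,z)\in\partial B_{\rho_Q}(x_Q)$ at which $u=M\ell_Q^{-\alpha}>(2^{-N}\ell_Q)^{-\alpha}$. Assign to $Q$ the dyadic cube $Q'\ni z$ of side $2^{-N}\ell_Q$. It is marked, and its center lies in $B'_{5\rho}(z_0)$.

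The cubes to which a given $Q'$ is assigned all have side $2^N\ell_{Q'}$. Let $Q$ be one of them with the largest $\rho_Q$. Any other one, $\tilde Q$, satisfies
\[
|z_{\tilde Q}-z_Q|\le2\rho_Q+\sqrt d\,\ell_{Q'}\le3\rho_Q .
\]
By \eqref{sparse} there are at most $CK^p$ of them. So the cubes of this step have total weight at most $CK^p2^{-N}\sigma_5$.

Adding all the contributions, we obtain
\[
\sigma\big(B'_\rho(z_0)\big)\le\big(CA^{-1}+CK^p2^{-N}+C(L)\tau\big)\sigma_5+C(K,L,\tau)\Theta .
\]
Choose $A$ large, which fixes $K$. Then choose $N$ large, which fixes $L$. Finally choose $\tau$ small. This proves \eqref{count}.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:main}.}
Let $u\not\equiv0$. We absorb the first term on the right of \eqref{count} by a covering argument, as in Simon \cite{Si97}. For $R\ge1$ put
\[
\Lambda=\sup\big\{\rho^p\sigma(B'_\rho(z_0)):\ B'_{10\rho}(z_0)\subset B'_R(0)\big\}.
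\]
This is finite, because $\sigma$ is locally finite. Take a ball $B'_\rho(z_0)$ admissible in this supremum. We can cover $B'_{5\rho}(z_0)$ by $C$ balls of radius $\rho/2$ centered in $B'_{5\rho}(z_0)$, and each of them is again admissible. So $\rho^p\sigma(B'_{5\rho}(z_0))\le C\Lambda$. By \eqref{lower}, $u\ge c(u)R^{-\kappa}$ in $B_R$. Since $\kappa(q-p)=p$, Proposition \ref{prop:count} gives
\[
\Lambda\le C\varepsilon\Lambda+C(\varepsilon,u)R^p .
\]
Choosing $\varepsilon$ small, we get $\Lambda\le C(u)R^p$. In particular $\sigma(B'_{R/10}(0))\le C(u)$ for all $R\ge1$, that is,
\[
\sigma(\R^d)<\infty .
\]

By Proposition \ref{prop:refl} and Lemma \ref{lem:energy}, for all $\rho>0$ and all small $\tau>0$,
\[
\int_{\R^k\times B'_{2\rho}(0)}\mathcal R[u]\le C\tau\,\sigma(\R^d)+\frac{C(\tau)}\rho .
\]
Let $\rho\to\infty$ and then $\tau\to0$. We find that $\mathcal R[u]=0$, so $u$ is radial in $y$. By Theorem \ref{thm:sym}, $u$ is a bubble.\qed

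\medskip
\noindent\textbf{Proof of Corollary \ref{cor}.}
An extremal exists by Theorem \ref{thm:BT}. If $u$ is any extremal, then so is $|u|$, and a positive multiple of $|u|$ solves \eqref{eq}. By Theorem \ref{thm:main}, $|u|$ is a multiple of a bubble. Then $u/|u|$ belongs to $W^{1,p}_{\loc}(\R^n)$ and takes only the values $\pm1$, so it is constant. By the invariances of \eqref{hsm}, every nonzero multiple of a bubble is an extremal.

Testing \eqref{eq} with $u_0$ gives $\int|\nabla u_0|^p=\int u_0^q/|y|=:I$. So $S_{p,1}=I^{\frac1q-\frac1p}=I^{-\frac1{2\gamma}}$. Integrating first in $z$,
\[
I=C_{p,n,k}^{\,q}\,\frac{2\pi^{k/2}}{\Gamma(\frac k2)}\cdot\frac{\pi^{d/2}\,\Gamma(\gamma-\frac d2)}{\Gamma(\gamma)}\int_0^\infty\frac{r^{k-2}\,dr}{(1+r)^{2\gamma-d}} .
\]
The last integral equals $\Gamma(k-1)\Gamma(\frac{n-1}{p-1})/\Gamma(2\gamma-d)$, which gives the stated value.\qed

\end{document}
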